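\documentclass[11pt,a4paper]{article}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{hyperref}

\DeclareMathOperator{\Dom}{Dom}
\DeclareMathOperator{\Ker}{Ker}
\DeclareMathOperator{\Image}{Image}
\DeclareMathOperator{\tr}{tr}
\newcommand{\Cyl}{\mathrm{Cyl}}
\newcommand{\ev}{\mathrm{ev}}
\newcommand{\vol}{\mathrm{vol}}
\newcommand{\CO}{\mathit{CO}}
\newcommand{\E}{\mathbb E}
\newcommand{\R}{\mathbf R}
\newcommand{\F}{\mathcal F}
\newcommand{\HH}{\mathcal H}
\newcommand{\I}{\mathcal I}
\newcommand{\RR}{\mathcal R}
\newcommand{\cA}{\mathcal A}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cL}{\mathcal L}
\newcommand{\cS}{\mathcal S}
\newcommand{\cW}{\mathcal W}
\newcommand{\cX}{\mathcal X}
\newcommand{\sI}{\mathsf I}
\newcommand{\sJ}{\mathsf J}
\newcommand{\ba}{\mathbf a}
\newcommand{\bb}{\mathbf b}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
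\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\begin{document}
\title{The vanishing of $L^2$ harmonic forms of every positive degree on based path spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Consider the based path space of a compact Riemannian manifold, with Brownian motion measure and the $H$-forms of Elworthy and Li. We show that exterior differentiation is closable in every degree, and that a Clark-Ocone operator contracts the resulting complex. The $L^p$ cohomology, $1<p<\infty$, therefore vanishes in all positive degrees, and in these degrees the Hodge-Kodaira Laplacian is bounded below by $1$. Spheres show that $1$ is the best universal constant in each degree. We also prove that a form lies in the domain of the exterior derivative as soon as its pullback to Wiener space does. For functions, this identifies the weak and strong Sobolev spaces and gives Markov uniqueness.
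\end{abstract}
\textbf{Keywords:} $L^2$ cohomology, Hodge decomposition, path space, It\^o map, Clark-Ocone formula, spectral gap, Markov uniqueness.\\
\textbf{MSC2020:} 58J65, 60H07, 58A12, 58A14.

\section{Introduction}

\paragraph{A.}
The Poincar\'e lemma on $\R^n$ has a quantitative version for the standard Gaussian measure: the Laplacian $\Delta_q=d^*d+dd^*$ on $q$-forms is the sum of the number operator and the constant $q$. Thus $\Delta_q\ge q$, and for $q\ge1$ every closed $L^2$ form has an $L^2$ primitive, with a bound independent of $n$. Shigekawa \cite{Sh} established this on abstract Wiener spaces.

\paragraph{B.}
Let $M$ be a compact Riemannian manifold without boundary, of dimension $n$. Let $C_{x_0}$ be the space of continuous paths $\sigma:[0,T]\to M$ with $\sigma_0=x_0$, and $\mu$ its Brownian motion measure. Functions on $C_{x_0}$ are differentiated along the Bismut tangent spaces $\HH_\sigma$. When $M$ is curved these are not stable under Lie brackets, which obstructs the construction of a de Rham complex from the spaces $\wedge^q\HH_\sigma$.

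Elworthy and Li \cite{EL00,EL08} introduced substitutes $\HH^{(q)}_\sigma\subset\wedge^qT_\sigma C_{x_0}$ for all $q$; the definition is recalled in Section \ref{sec:setup}. Here $\HH^{(1)}$ is $\HH$ with its damped inner product. We write $L^p\Omega^q$ for the space of $L^p$ sections of $\HH^{(q)*}$, the $L^p$ $H$-$q$-forms. Their programme is to obtain a complex
\begin{equation}\label{eq:complex}
L^2\Omega^0\xrightarrow{\ d^0\ }L^2\Omega^1\xrightarrow{\ d^1\ }L^2\Omega^2\xrightarrow{\ d^2\ }\cdots
\end{equation}
by closing the ordinary exterior derivative of smooth cylindrical forms.

\paragraph{C.}
Closability of $d^1$ is proved in \cite{EL00,EL08}. The corresponding theory for two-forms is announced in \cite{EL06,EL08}, and the key estimate is described in \cite{EL06} as unknown in higher degrees. Fang \cite{Fa} proved the spectral gap for functions. Elworthy and Yang \cite{EY} proved that the first cohomology of \eqref{eq:complex} is trivial and that $\Delta_1$ has a spectral gap. We know of no earlier vanishing theorem for \eqref{eq:complex} in a degree $q\ge2$ in the presence of curvature.

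\paragraph{D.}
We prove the following statements. In (1), (2) and (4), $M$, $x_0$ and $T$ are arbitrary.
\begin{enumerate}
\item[(1)] Exterior differentiation is closable in $L^p\Omega^q$ for all $q\geq0$ and $1<p<\infty$ (Corollary \ref{co:closable}).
\item[(2)] There are bounded operators $\CO:L^p\Omega^q\to L^p\Omega^{q-1}$, of norm at most $1$ for $p=2$, such that
\[
\phi=d\,\CO(\phi)+\CO(d\phi),\qquad \phi\in\Dom(d^q),\ q\ge1
\]
(Theorem \ref{th:CO}). Hence all the cohomology of positive degree vanishes, and
\[
L^2\Omega^q=\Image(d^{q-1})\oplus\Image(d^{q*}),\qquad \Delta_q\ge1,\qquad q\ge1
\]
(Theorem \ref{th:main}).
\item[(3)] For each $q\ge1$, no constant larger than $1$ is valid for all $M$ and $T$ (Theorem \ref{th:sharp}). In particular the flat bound $\Delta_q\ge q$ fails in general for every $q\ge2$.
\item[(4)] An $L^2$ $H$-form is in $\Dom(d^q)$ if and only if its pullback by the It\^o map has a weak exterior derivative in $L^2$ (Theorem \ref{th:weak}). For $q=0$ this gives the equality $\mathbb W^{2,1}=\mathbb D^{2,1}$ and Markov uniqueness, which were left open in \cite{EL06,ELT,EL07}.
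\end{enumerate}

\paragraph{E.}
The plan of deducing closability from continuity of the pullback by an It\^o map is due to Elworthy and Li. We obtain that continuity from a reverse Jensen inequality for the redundant noise, proved by induction on the degree for all moments at once. No explicit description of $\HH^{(q)}$ is needed, and neither is the torsion identity on which \cite{EY} relies. The complex \eqref{eq:complex} then becomes a closed subcomplex of Shigekawa's. On the latter there is Yang's Clark-Ocone formula for forms \cite{Ya}, whose possible extension to curved path spaces is suggested in \cite{Ya}. We show that her operator preserves the subcomplex.

For (4) we use the conditioned chaos expansions considered for functions in \cite{ELT,EL07}. The new point is that differentiating $N$ successive orthogonal projections costs a factor of order $\sqrt N$, rather than $N$.

\subsection{Related theories}
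For a compact Lie group with a flat invariant connection, Fang and Franchi \cite{FF} transferred Shigekawa's results to the path group in all degrees. L\'eandre \cite{Le} obtained vanishing results on general based path spaces for a different complex, which has no Hodge Laplacian. For loop spaces, which are not considered here, see Kusuoka \cite{Ku} and Aida \cite{Ai}.

\section{It\^o maps and $H$-forms}\label{sec:setup}
The material of this section comes from \cite{Sh,EYor,ELL,EL08}.

\paragraph{A.}
Let $C_0=C_0([0,T];\R^m)$ be Wiener space, with canonical Brownian motion $B$, filtration $\F_t$ and Cameron-Martin space $H$. We use the determinant convention for exterior products and their inner products, as in \cite{Sh}. The convention of \cite{EL08,EY} differs by constants depending on the degree; our $\Delta_1$ is the operator written $2d^{1*}d^1+dd^*$ in \cite{EY}.

An element $\Phi\in\wedge^qH^*$ has an alternating kernel, with
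\[
\Phi(h^1,\dots,h^q)=\int_{[0,T]^q}\Phi(s)(\dot h^1_{s_1},\dots,\dot h^q_{s_q})\,ds,
\qquad |\Phi|^2=\int_{\Sigma_q}|\Phi(s)|^2ds,
\]
where $\Sigma_q=\{T\ge s_1>\dots>s_q>0\}$. We specify kernels on $\Sigma_q$ and write $s=(s_1,s')$. Thus $s_1$ is always the \emph{latest} time.

A \emph{polynomial form} on $C_0$ is a polynomial in finitely many increments of $B$ and their differentials. On such forms $d$ is closable in $L^p$, $1<p<\infty$, and its closure is again written $d$. By the chaos decomposition, polynomial forms are a core for both $d$ and $d^*$ in $L^2$. Hence for $L^2$ forms $\Phi$ and $\Psi$,
\begin{equation}\label{eq:flatweak}
\Phi\in\Dom(d),\ d\Phi=\Psi
\iff
\E\langle\Phi,d^*U\rangle=\E\langle\Psi,U\rangle\ \text{ for all polynomial }U.
\end{equation}
Pointwise norms are written $|\cdot|$, $L^p$ norms $\|\cdot\|_p$, and $\|\cdot\|=\|\cdot\|_2$.

\paragraph{B.}
Fix a smooth surjective bundle map $X:M\times\R^m\to TM$ which induces the metric and the Levi-Civita connection; the tangential projection of an isometric embedding is an example. Put $Y=X^*$, so that $P=YX$ is a field of orthogonal projections of $\R^m$, and let $P^\perp=1-P$. Then
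\begin{equation}\label{eq:LW}
(\nabla_vX)(P(x)\epsilon)=0,\qquad v\in T_xM,\ \epsilon\in\R^m
\end{equation}
(\cite{ELL}, Proposition 1.1.1). Write $X_i=X(\epsilon_i)$ for the standard basis $\epsilon_i$ of $\R^m$. Let $\xi_{s,t}$ be the flow of $dx_t=X(x_t)\circ dB_t$ and $x_t=\xi_{0,t}(x_0)$. The It\^o map $\I=x_\cdot:C_0\to C_{x_0}$ has law $\mu$. We abbreviate $P_t=P(x_t)$.

Let $\Cyl^q$ be the space of forms $\phi=\ev_{t_1,\dots,t_k}^*\psi$, where $0<t_1<\dots<t_k\le T$ and $\psi$ is a smooth $q$-form on $M^k$. By Bismut's formula for $T\I$, the pullback of $\phi$ has kernel
\begin{equation}\label{eq:kernel}
\I^*\phi(s)(w_1,\dots,w_q)=\phi(v^1,\dots,v^q),\qquad
v^j_t=\mathbf 1_{t\ge s_j}\,T\xi_{s_j,t}X(x_{s_j})w_j .
\end{equation}
Each $\phi\in\Cyl^q$ is a finite sum of forms $f_0\,df_1\wedge\dots\wedge df_q$ with $f_j\in\Cyl^0$, and each $f_j\circ\I$ is smooth in the sense of Malliavin. So $\I^*\phi$ is in the domain of $d$ in every $L^p$, with $d\I^*\phi=\I^*d\phi$.

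\paragraph{C.}
Let $\F^\I_t$ be the filtration of $x_\cdot$, and let a bar denote conditional expectation given $\F^\I_T$. We identify $\F^\I_T$-measurable variables with functions on $C_{x_0}$. The filtration $\F_t$ is generated by two independent Brownian motions. One is the anti-development $\breve B$ of $x_\cdot$, which generates $\F^\I_t$; the other is the redundant noise $\beta$. The differentials $P_tdB_t$ and $P^\perp_tdB_t$ are the images of $d\breve B_t$ and $d\beta_t$ under $\F^\I_t$-adapted isometries. Consequently the conditional expectations given $\F_t$ and $\F^\I_T$ commute, their product is the one given $\F^\I_t$, and for adapted square integrable $u$,
\begin{equation}\label{eq:filter}
\overline{\int_0^T\langle u_t,dB_t\rangle}=\int_0^T\langle P_t\bar u_t,dB_t\rangle .
\end{equation}

Identify each $T_{\sigma_t}M$ with $\R^n$ by a parallel orthonormal frame $e_1,\dots,e_n$. Conditionally on $\I=\sigma$, the matrix $V_{s,t}$ of $T_{x_s}\xi_{s,t}$ solves the It\^o equation
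\begin{equation}\label{eq:V}
dV_{s,t}=\sum_kA^k_tV_{s,t}\,d\beta^k_t-\tfrac12\mathrm{Ric}_tV_{s,t}\,dt,\qquad V_{s,s}=1
\end{equation}
(\cite{EL08}, Section 3). The matrices $A^k_t$ and $\mathrm{Ric}_t$ depend only on $\sigma$. They are continuous in $t$, and bounded uniformly in $(t,\sigma)$. Write $\E^\beta$ for integration over $\beta$ with $\sigma$ fixed. By \cite{EYor,ELL},
\begin{equation}\label{eq:W}
\E^\beta(\wedge V_{s,t})=W_{s,t},\qquad\text{where}\quad \partial_tW_{s,t}=-\tfrac12\RR_tW_{s,t},\quad W_{s,s}=1 .
\end{equation}
Here $\RR_t$ is the Weitzenb\"ock curvature at $\sigma_t$, acting on $\wedge\R^n$ or its dual. The Hodge Laplacian of $M$ is $-\tr\nabla^2+\RR$.

\paragraph{D.}
By definition, $\HH^{(q)}_\sigma$ is the image of $\overline{\wedge^qT\I}_\sigma:\wedge^qH\to\wedge^qT_\sigma C_{x_0}$, with the quotient inner product. Composition with this map is an isometric embedding $\phi\mapsto\hat\phi$ of $\HH^{(q)*}_\sigma$ into $\wedge^qH^*$. For cylindrical forms,
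\begin{equation}\label{eq:hat}
\hat\phi=\overline{\I^*\phi},\qquad |\phi|_\sigma=|\hat\phi(\sigma)| .
\end{equation}
The space $\Cyl^q$ is dense in $L^p\Omega^q$ for $1\le p<\infty$. Indeed, it is a module over $\Cyl^0$, and countably many of its elements separate the points of almost every $\HH^{(q)}_\sigma$.

\section{Continuity of the pullback and closability}\label{sec:pullback}

\subsection{Forms at a fixed path}
Fix a path $\sigma$ along which \eqref{eq:V} and \eqref{eq:W} hold, and work in the parallel frame. We replace $X(x_{s_j})w_j$ in \eqref{eq:kernel} by a vector $u_j\in\R^n$. Kernels then take values in $\otimes^q\R^{n*}$, and their norms are unchanged.

Let $\Lambda=\bigoplus_l\Lambda^l$ be the exterior algebra of $\R^{n*}$, with generators $e^a$. For $\gamma\in\Lambda$, let $\gamma[r]$ be the form on $\R^n$-valued paths obtained by evaluating at time $r$ and applying $\gamma$. Let $\cA_t=\bigoplus_q\cA^q_t$ be the exterior algebra generated by the $e^a[r]$, $0<r\le t$. Let $\iota_a[t]$ be the interior product with the path $\mathbf 1_{\{t\}}e_a$.

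The value of a cylindrical form at $\sigma$ is an element of $\cA_T$. For any $\phi\in\cA^q_T$, formula \eqref{eq:kernel} defines $\I^*\phi$ as a function of $\beta$. We put $\hat\phi=\E^\beta\I^*\phi$ and $|\phi|=|\hat\phi|$, in agreement with \eqref{eq:hat}.

Define $G_t$ on paths by $(G_tv)_r=v_r$ for $r\le t$ and $(G_tv)_r=V_{t,r}v_t$ for $r>t$. Set
\[
E_t\phi=\E^\beta(G_t^*\phi)\in\cA_t .
\]
Since $V$ has independent increments, $E_tE_{t'}=E_t$ for $t\le t'$. By \eqref{eq:W},
\begin{equation}\label{eq:Et}
E_t(\phi'\wedge\gamma[t'])=\phi'\wedge(W_{t,t'}^*\gamma)[t],\qquad \phi'\in\cA_t,\ t\le t'.
\end{equation}
These two rules determine $E_t\phi$. In particular its coefficients are $C^1$ in $t$ between the finitely many times occurring in $\phi$.

\begin{lemma}\label{le:rep}
Let $\phi\in\cA^q_T$ with $q\ge1$, and put $\phi^a_t=\iota_a[t]E_t\phi\in\cA^{q-1}_t$. Then
\begin{equation}\label{eq:rep}
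\I^*\phi=Z+\sum_{k,a,b}\int_0^T(A^k_t)_{ab}\ \I^*(e^b[t])\wedge\I^*\phi^a_t\ d\beta^k_t,
\end{equation}
where $Z(t,s')(e_a,\cdot)=\I^*\phi^a_t(s')$. Moreover,
\begin{equation}\label{eq:rec}
\widehat{E_t\phi}(s)=\mathbf 1_{s_1\le t}\,\hat\phi(s),\qquad
\hat\phi(t,s')(e_a,\cdot)=\widehat{\phi^a_t}(s'),\qquad
|\phi|^2=\sum_a\int_0^T|\phi^a_t|^2dt .
\end{equation}
\end{lemma}

\begin{proof}
Fix $s\in\Sigma_q$ and $u_1,\dots,u_q\in\R^n$, and let $v^j_t=\mathbf 1_{t\ge s_j}V_{s_j,t}u_j$. For $t\ge s_1$ we have $G_tv^j=v^j$. The map $G_t$ uses only the restriction of a path to $[0,t]$, and it is independent of $\beta|_{[0,t]}$. Therefore
\[
\zeta_t=(E_t\phi)(v^1,\dots,v^q),\qquad s_1\le t\le T,
\]
is a martingale in the filtration of $\beta$, with terminal value $\I^*\phi(s)(u_1,\dots,u_q)$. On $[0,s_1]$ the path $v^1$ equals $\mathbf 1_{\{s_1\}}u_1$, so $\zeta_{s_1}=Z(s)(u_1,\dots,u_q)$.

Apply It\^o's formula and \eqref{eq:V} between the times occurring in $\phi$. As $\zeta$ is a Brownian martingale, it has neither drift nor jumps, and so
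\[
d\zeta_t=\sum_{k,a,b}(A^k_t)_{ab}\,(e^b[t]\wedge\phi^a_t)(v^1,\dots,v^q)\,d\beta^k_t .
\]
The integrand vanishes for $t<s_1$, because $v^1=0$ on $[0,t]$. This proves \eqref{eq:rep} for the kernels at each $s$, hence in $\wedge^qH^*$ by the stochastic Fubini theorem.

The first two identities in \eqref{eq:rec} express the constancy of $\E^\beta\zeta_t$, together with the fact that kernels of elements of $\cA_t$ vanish when one of their times exceeds $t$. The third follows from the second.
\end{proof}

\begin{remark}\label{re:intrinsic}
Formulae \eqref{eq:Et} and \eqref{eq:rec} compute $\hat\phi$ recursively from the Weitzenb\"ock curvatures along $\sigma$. So the spaces $\HH^{(q)}$ and their inner products do not depend on $X$, as announced in \cite{EL08}.
\end{remark}

\subsection{A reverse Jensen inequality}

\begin{theorem}\label{th:jensen}
For $q\ge0$ and $1\le p<\infty$ there is a constant $C_{q,p}$, depending also on $X$ and $T$, such that for almost every $\sigma$ and all $\phi\in\cA^q_T$,
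\[
|\phi|\le\big(\E^\beta|\I^*\phi|^p\big)^{1/p}\le C_{q,p}|\phi| .
\]
\end{theorem}

\begin{proof}
The first inequality is Jensen's. We prove the second by induction on $q$, for all $p\ge2$ simultaneously. It is trivial for $q=0$. In this proof $\|\cdot\|_p$ refers to $\E^\beta$.

The coefficients of \eqref{eq:V} are bounded and $|\I^*(e^b[t])|^2\le\int_0^t|V_{s,t}|^2ds$. Hence $\|\I^*(e^b[t])\|_{2p}$ is bounded uniformly in $t$ and $\sigma$. Also $|Z|^2=\sum_a\int_0^T|\I^*\phi^a_t|^2dt$. Apply to \eqref{eq:rep} the Burkholder inequality in Hilbert space, then Minkowski's and H\"older's inequalities:
\begin{align*}
\|\I^*\phi\|_p^2
&\le C\sum_a\int_0^T\Big(\|\I^*\phi^a_t\|_p^2+\sum_b\|\I^*(e^b[t])\|_{2p}^2\,\|\I^*\phi^a_t\|_{2p}^2\Big)dt\\
&\le C'\,C_{q-1,2p}^2\sum_a\int_0^T|\phi^a_t|^2dt .
\end{align*}
By \eqref{eq:rec} the last sum is $|\phi|^2$.
\end{proof}

\begin{corollary}\label{co:closable}
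Let $q\ge0$ and $1<p<\infty$. The pullback extends to $L^p\Omega^q$, with $\overline{\I^*\phi}=\hat\phi$ and
\begin{equation}\label{eq:equiv}
\|\phi\|_p\le\|\I^*\phi\|_p\le C_{q,p}\|\phi\|_p .
\end{equation}
Exterior differentiation on $\Cyl^q$ determines a closable operator from $L^p\Omega^q$ to $L^p\Omega^{q+1}$. Its closure $d=d^q$ maps into $\Ker(d^{q+1})$, and $d\I^*\phi=\I^*d\phi$ for $\phi\in\Dom(d^q)$.
\end{corollary}

\begin{proof}
Integration over $\sigma$ gives \eqref{eq:equiv} on $\Cyl^q$, and the extension follows by density. Suppose that $\phi_j\in\Cyl^q$, $\phi_j\to0$ and $d\phi_j\to\eta$. Then $\I^*\phi_j\to0$ and $d\I^*\phi_j\to\I^*\eta$. Since $d$ is closed on Wiener space, $\I^*\eta=0$, and so $\eta=0$. Taking a constant sequence shows also that the $H$-form $d\phi$ depends only on the $H$-form $\phi$. The last two assertions hold on $\Cyl^q$ and pass to the closure.
\end{proof}

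\section{It\^o integrals of forms}

\subsection{Forms on Wiener space}
For an $L^2$ form $\Phi$ on $C_0$ put
\[
(\cE_t\Phi)(s)=\mathbf 1_{s_1\le t}\,\E[\Phi(s)\,|\,\F_t],
\]
omitting the indicator in degree zero. A square integrable process $u_t=(u^1_t,\dots,u^m_t)$ of $q$-forms is called \emph{adapted} if $\cE_tu_t=u_t$ for almost all $t$. It determines a $q$-form and a $(q+1)$-form,
\[
\sI(u)=\sum_i\int_0^Tu^i_t\,dB^i_t,\qquad \sJ(u)(t,s)(\epsilon_i,\cdot)=u^i_t(s).
\]
The maps $\sI$ and $\sJ$ are $L^2$ isometries with orthogonal ranges. Applying the martingale representation theorem to $\Phi(s)$ on $[s_1,T]$, we can write any $L^2$ form of positive degree uniquely as
\begin{equation}\label{eq:ab}
\Phi=\sI(\ba\Phi)+\sJ(\bb\Phi),\qquad
(\bb^i_t\Phi)(s')=\E[\Phi(t,s')(\epsilon_i,\cdot)\,|\,\F_t]\quad\text{for }(t,s')\in\Sigma_q,
\end{equation}
with $\ba\Phi$ and $\bb\Phi$ adapted. In degree zero $\Phi=\E\Phi+\sI(\ba\Phi)$, and we put $\bb\Phi=0$. The following lemma is a reformulation of computations in \cite{Ya}.

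\begin{lemma}\label{le:flat}
\begin{enumerate}
\item[(i)] The operator $\cE_t$ preserves $\Dom(d)$ and commutes with $d$.
\item[(ii)] If $u\in L^2([0,T];\Dom(d)^m)$ is adapted, then $\sI(u)\in\Dom(d)$ and $d\sI(u)=\sI(du)+\sJ(u)$.
\item[(iii)] If $\Phi\in\Dom(d)$, then $\bb\Phi\in L^2([0,T];\Dom(d)^m)$ and $\ba\Phi=d\,\bb\Phi+\bb\,d\Phi$.
\end{enumerate}
Here $\Dom(d)$ carries its graph norm.
\end{lemma}

\begin{proof}
(i) On a polynomial form, $\cE_t$ integrates out the increments after $t$ and sets their differentials equal to zero. This commutes with $d$. Now take closures.

(ii) Let $u_t=\mathbf 1_{(r,r']}(t)\,U\epsilon_i$ with $U=\cE_rU$ polynomial. Then the formula is the Leibniz rule for $(B^i_{r'}-B^i_r)U$. Such processes are total among the adapted ones. To see this, take a fine uniform partition and replace $u$ on each interval $(r,r']$ by its mean over the preceding interval, and by zero on the first. Then approximate each mean by polynomial forms and apply $\cE_r$.

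(iii) On polynomial forms, let $D_{t,i}$ be the Malliavin derivative at $(t,\epsilon_i)$, and let $\iota_{t,i}$ insert $(t,\epsilon_i)$ in the first slot of the alternating kernel. These are the Lie derivative and the interior product for a constant vector field in the finitely many variables involved. Thus $D_{t,i}=d\iota_{t,i}+\iota_{t,i}d$. We have $\bb^i_t=\cE_t\iota_{t,i}$, and $\ba^i_t=\cE_tD_{t,i}$ by the classical Clark-Ocone formula. So (i) gives the identity for polynomial forms. It extends to $\Dom(d)$ since $\ba$ and $\bb$ are bounded and $d$ is closed.
\end{proof}

Put $K\Phi=\sI(\bb\Phi)$. By (ii) and (iii), $K$ preserves $\Dom(d)$, and we recover Yang's formula
\begin{equation}\label{eq:yang}
\Phi=dK\Phi+Kd\Phi,\qquad\Phi\in\Dom(d).
\end{equation}
In degree zero, $dK\Phi$ is to be replaced by $\E\Phi$.

\subsection{Forms pulled back from $C_{x_0}$}
We need three spaces of $q$-forms on $C_0$:
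\begin{itemize}
\item $\cS^q$, the closure of $\I^*\Cyl^q$ in $L^2$;
\item $\cW^q=\cS^q\cap\Dom(d)$, with the graph norm;
\item $\cD^q_p$, the closure of $\I^*\Cyl^q$ for the $L^p$ graph norm of $d$, where $2\le p<\infty$.
\end{itemize}
We write $\cD^q=\cD^q_2$, and often omit the degree. Clearly $\cD^q\subset\cW^q$. By Corollary \ref{co:closable}, $\cS^q=\I^*L^2\Omega^q$, and $\cD^q_p$ is the pullback of the $L^p$ domain of $d^q$.

\begin{lemma}\label{le:mult}
Let $f\in C^\infty(M)$ and $F=f(x_t)$. Then
\begin{equation}\label{eq:mult}
\|dF\wedge\Phi\|\le C\|\Phi\|,\qquad\Phi\in\cS^q,
\end{equation}
and multiplication by $F$ is bounded on each of $\cS^q$, $\cW^q$ and $\cD^q_p$. The bounds are uniform in $t$.
\end{lemma}

\begin{proof}
The conditional moments of $|dF|$ are uniformly bounded. For $\phi\in\Cyl^q$, the Cauchy-Schwarz inequality and Theorem \ref{th:jensen} therefore give
\[
\E^\beta|dF\wedge\I^*\phi|^p\le C|\phi|_\sigma^p\le C\,\E^\beta|\I^*\phi|^p .
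\]
Taking closures proves \eqref{eq:mult} and the assertions for $\cS$ and $\cD_p$.

If $\Phi\in\cW$, approximate it in graph norm by polynomial forms $\Phi_j$. Then $F\Phi_j\to F\Phi$ in $L^2$, and $d(F\Phi_j)\to F\,d\Phi+dF\wedge\Phi$ in $L^{3/2}$. The latter limit is in $L^2$ by \eqref{eq:mult}, so \eqref{eq:flatweak} identifies it with $d(F\Phi)$.
\end{proof}

Let $\phi=\ev^*_{t_1,\dots,t_k}\psi\in\Cyl^q$, and suppose that exactly $j$ of the times $t_i$ are less than $t$. Define
\[
\Xi_t:M^j\times M\to M^k,\qquad \Xi_t(z,x)=(z,\xi_{t,t_{j+1}}(x),\dots,\xi_{t,t_k}(x)).
\]
The derivatives of the flow have moments of all orders. So $\psi_t=\E\,\Xi_t^*\psi$ is a smooth form on $M^j\times M$, bounded in $C^1$ uniformly in $t$. We regard forms on $M^j\times M$ as cylindrical forms, using the times $t_1,\dots,t_j,t$.

\begin{lemma}\label{le:cyl}
With this notation, and with $\iota_{X_i}$ acting in the last factor of $M^j\times M$,
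\begin{equation}\label{eq:cyl}
\cE_t\I^*\phi=\I^*\psi_t,\qquad \bb^i_t\,\I^*\phi=\I^*(\iota_{X_i}\psi_t).
\end{equation}
For every $\Phi\in\cS$, the components of $\ba\Phi$ and $\bb\Phi$ take values in $\cS$, and for almost all $t$,
\begin{equation}\label{eq:constraint}
P_t^\perp\,\bb_t\Phi=0,\qquad P_t^\perp\,\ba_t\Phi=dP_t\wedge\bb_t\Phi .
\end{equation}
Here $dP_t$ is the $H$-derivative of the matrix $P(x_t)$.
\end{lemma}

\begin{proof}
If $s_1\le t$, each path in \eqref{eq:kernel} satisfies $v_r=T\xi_{t,r}v_t$ for $r\ge t$. Thus $\I^*\phi(s)$ is the value of $\Xi_t^*\psi$ on the vectors $(v_{t_1},\dots,v_{t_j},v_t)$, $v=v^1,\dots,v^q$. These vectors are $\F_t$-measurable, while $\Xi_t$ is independent of $\F_t$. This gives the first identity in \eqref{eq:cyl}. If $s_1=t$ and $w_1=\epsilon_i$, the first vector is $(0,\dots,0,X_i(x_t))$, which gives the second.

For $\Phi=\I^*\phi$ it follows that $\bb\Phi$ is $\cS$-valued, and that $P^\perp\bb\Phi=0$ because $XP^\perp=0$. The same holds for $d\Phi=\I^*d\phi$. By Lemma \ref{le:flat}(iii), $\ba\Phi$ is $\cS$-valued and
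\[
P^\perp\ba\Phi=P^\perp d\,\bb\Phi=d(P^\perp\bb\Phi)+dP\wedge\bb\Phi=dP\wedge\bb\Phi .
\]
All these statements extend to $\cS$ by continuity, using \eqref{eq:mult}.
\end{proof}

For adapted $u$ we write $\sI_P(u)=\sI(Pu)$, where $(Pu)_t=P_tu_t$.

\begin{proposition}\label{pr:IP}
Let $\cX$ be one of the spaces $\cS^q$, $\cW^q$, $\cD^q_p$. Then $\sI_P$ maps the adapted elements of $L^2([0,T];\cX^m)$ continuously into $\cX$.
\end{proposition}

\begin{proof}
The norm estimates follow from Lemmas \ref{le:flat}(ii) and \ref{le:mult}, together with Burkholder's and Minkowski's inequalities when $p>2$. We must show that the values lie in $\cX$. The case of $\cW$ follows from that of $\cS$.

For $\cS$ and $\cD_p$, use the approximation in the proof of Lemma \ref{le:flat}(ii), with $\I^*\Cyl^q$ in place of the polynomial forms. This is possible because $\cE_r$ preserves $\I^*\Cyl^q$, commutes with $d$, and is a contraction in $L^p$. We are reduced to $u_t=\mathbf 1_{(r,r']}(t)\,(\I^*\chi)\epsilon_i$, with $\chi$ cylindrical and $\cE_r\I^*\chi=\I^*\chi$. Then
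\[
\sI_P(u)=\theta\,\I^*\chi,\qquad \theta=\int_r^{r'}\langle P_t\epsilon_i,dB_t\rangle .
\]
By H\"older's inequality it suffices to show that $\theta$ belongs to the algebra $\bigcap_p\cD^0_p$.

Write the one-form $\langle Y,\epsilon_i\rangle$ on $M$ as a finite sum $\sum_kg_k\,df_k$. Then
\[
\theta=\sum_k\int_r^{r'}g_k(x_t)\,dM^k_t,\qquad M^k_t=f_k(x_t)-\tfrac12\int_0^t(\tr\nabla^2f_k)(x_s)\,ds .
\]
For smooth $f$, the map $t\mapsto f(x_t)$ is continuous into every $\cD^0_p$. So each $M^k_t$ lies in our algebra, as do the left-point Riemann sums for $\theta$. These sums are It\^o integrals with respect to $B$, whose integrands converge to $P_t\epsilon_i$ in every $\cD^0_p$, uniformly in $t$. Hence the sums converge to $\theta$ in every $L^p$ graph norm.
\end{proof}

\section{A Clark-Ocone formula in all degrees and the vanishing theorem}

Let $\phi\in L^2\Omega^q$ with $q\ge1$. By \eqref{eq:constraint} and Proposition \ref{pr:IP}, the form $K\I^*\phi=\sI_P(\bb\,\I^*\phi)$ lies in $\cS^{q-1}$. So there is a unique $\CO(\phi)\in L^2\Omega^{q-1}$ with
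\[
\I^*\CO(\phi)=K\I^*\phi .
\]
Conditioning on $\I$ and using \eqref{eq:filter}, we get $\widehat{\CO(\phi)}=\sI(\bb\hat\phi)$. In the parallel frame this reads
\begin{equation}\label{eq:COdef}
\widehat{\CO(\phi)}(s')=\sum_a\int_{s_2}^T\E\big[\hat\phi(t,s')(e_a,\cdot)\,\big|\,\F^\I_t\big]\,d\breve B^a_t,
\qquad s'=(s_2,\dots,s_q),
\end{equation}
with lower limit $0$ if $q=1$. Thus $\CO$ does not depend on $X$. For $q=1$ it is the operator of \cite{EY}.

\begin{theorem}\label{th:CO}
Let $q\ge1$ and $1<p<\infty$. Formula \eqref{eq:COdef} defines a bounded operator $\CO:L^p\Omega^q\to L^p\Omega^{q-1}$, of norm at most $1$ if $p=2$. If $\phi$ is in the $L^p$ domain of $d^q$, then $\CO(\phi)$ is in that of $d^{q-1}$, and
\begin{equation}\label{eq:CO}
\phi=d\,\CO(\phi)+\CO(d\phi).
\end{equation}
In particular $\Ker(d^q)=\Image(d^{q-1})$ in $L^p\Omega^q$.
\end{theorem}

\begin{proof}
For $p=2$ the bound follows from the It\^o isometry and Jensen's inequality. For other $p$ it follows from Burkholder's inequality and Stein's inequality \cite{St}. The latter says that $(f_t)\mapsto(\E[f_t|\F^\I_t])$ is bounded for the norm $\|(\int_0^T|f_t|^2dt)^{1/2}\|_p$ on Hilbert space valued processes.

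If $\phi\in\Cyl^q$, then \eqref{eq:cyl} shows that $\bb\,\I^*\phi$ is a bounded process in every $\cD_p$. By Proposition \ref{pr:IP}, $\I^*\CO(\phi)\in\cD_p$ for all $p\ge2$. Hence $\CO(\phi)$ is in the $L^p$ domain of $d^{q-1}$ for all $1<p<\infty$. By \eqref{eq:yang},
\[
\I^*\big(d\,\CO(\phi)+\CO(d\phi)\big)=dK\I^*\phi+Kd\I^*\phi=\I^*\phi .
\]
Since $\I^*$ is injective, \eqref{eq:CO} holds for cylindrical $\phi$.

In general take $\phi_j\in\Cyl^q$ converging to $\phi$ in graph norm. Then $\CO(\phi_j)\to\CO(\phi)$ and $d\,\CO(\phi_j)\to\phi-\CO(d\phi)$. The result follows because $d^{q-1}$ is closed.
\end{proof}

From now on $p=2$. By Corollary \ref{co:closable}, \eqref{eq:complex} is a complex of closed densely defined operators. It therefore has self-adjoint Laplacians $\Delta_q=d^*d+dd^*$, with quadratic forms $\|d\phi\|^2+\|d^*\phi\|^2$. We can now state the principal theorem.

\begin{theorem}\label{th:main}
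Let $M$ be a compact Riemannian manifold, $T>0$ and $q\ge1$. A form $\phi\in L^2\Omega^q$ satisfies
\[
\phi=d\,\CO(\phi)\quad\text{if }d\phi=0,\qquad\qquad
\phi=d^*\CO^*(\phi)\quad\text{if }d^*\phi=0 .
\]
The images of $d^{q-1}$ and $d^{q*}$ are closed, and
\[
L^2\Omega^q=\Image(d^{q-1})\oplus\Image(d^{q*}).
\]
For all $\phi\in\Dom(d)\cap\Dom(d^*)$ of degree $q$,
\begin{equation}\label{eq:gap}
\|\phi\|^2\le\|d\phi\|^2+\|d^*\phi\|^2 .
\end{equation}
Thus $\Delta_q\ge1$, and there are no non-zero $L^2$ harmonic $q$-forms.
\end{theorem}

\begin{proof}
The formula for closed forms is \eqref{eq:CO}. If $d^*\phi=0$, then \eqref{eq:CO} gives
\[
\langle\phi,\chi\rangle=\langle\phi,\CO(d\chi)\rangle=\langle\CO^*(\phi),d\chi\rangle,\qquad\chi\in\Dom(d^q),
\]
which is the formula for co-closed forms. So $\Image(d^{q-1})=\Ker(d^q)$ is closed, and its orthogonal complement $\Ker(d^{(q-1)*})$ equals $\Image(d^{q*})$.

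For \eqref{eq:gap}, write $\phi=\phi_1+\phi_2$ with $\phi_1$ closed and $\phi_2$ co-closed. Then
\begin{align*}
\|\phi_1\|^2&=\langle d\,\CO(\phi_1),\phi\rangle\le\|\phi_1\|\,\|d^*\phi\|,\\
\|\phi_2\|^2&=\langle d^*\CO^*(\phi_2),\phi\rangle\le\|\phi_2\|\,\|d\phi\| .\qedhere
\end{align*}
\end{proof}

\section{Paths on spheres: optimality of the spectral gap}

Let $\lambda_q$ be the bottom of the spectrum of $\Delta_q$. In this section $M$ is the unit sphere $S^n$, $n\ge2$, and constants $C$ depend only on $n$. We shall find a closed $n$-form $\omega$ for which $\CO(\omega)$ has the same norm as $\omega$ and is almost co-closed.

On $\Lambda^l$ the operator $\frac12\RR$ is the scalar $\kappa_l=\frac12l(n-l)$. Note that
\begin{equation}\label{eq:kappa}
\kappa_{i+l}=\kappa_i+\kappa_l-il,\qquad \kappa_n=0,\qquad \kappa_l\ge\tfrac12\quad(1\le l\le n-1).
\end{equation}
By Remark \ref{re:intrinsic}, the kernels $\hat\phi$ and inner products of elements of $\cA_t$ now depend neither on $\sigma$ nor on $T\ge t$.

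\subsection{The operators $\Pi_t$}
Consider a family $\chi_t$, $r<t<r'$, which is a finite sum of terms $\chi'\wedge\gamma(t)[t]$, with $\chi'\in\cA_r$ and $\gamma:[r,r']\to\Lambda$ of class $C^1$. Let $\cL=\partial_t-\frac12\RR$ act on the factors $\gamma(t)$, and write $\iota_a$ for $\iota_a[t]$.

By \eqref{eq:rec}, the kernel $\hat\chi_t(s)$ vanishes for $t<s_1$, and at $t=s_1$ its components are $\widehat{\iota_a\chi_t}(s')$. For $t>s_1$ it equals $\widehat{E_{r\vee s_1}\chi_t}(s)$, whose $t$-derivative is $\widehat{\cL\chi_t}(s)$ by \eqref{eq:Et}. So for two such families,
\begin{equation}\label{eq:ode}
\frac d{dt}\langle\chi_t,\eta_t\rangle
=\langle\cL\chi_t,\eta_t\rangle+\langle\chi_t,\cL\eta_t\rangle+\sum_a\langle\iota_a\chi_t,\iota_a\eta_t\rangle .
\end{equation}
The same description shows that $\hat\chi_t$ is continuous in $L^2$ up to the endpoints. At $t=r>0$ the limit is the kernel of the sum of the terms $\chi'\wedge\gamma(r)[r]$. If $r=0$ and the degree is positive, the limit is zero. Thus no jumps arise when we concatenate families below.

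For $0\le j\le n-1$ put $\nu_j=(n-1)(n-2)\cdots(n-j)$, with $\nu_0=1$. Define $\Pi_t:\cA^j_t\to\Lambda^j$ by
\[
\langle\Pi_t\phi,\gamma\rangle=\nu_j\langle\phi,\gamma[t]\rangle,\qquad\gamma\in\Lambda^j .
\]
Taking $\eta_t=\gamma[t]$ in \eqref{eq:ode}, we obtain in degree $j$
\begin{equation}\label{eq:Pi}
\frac d{dt}\Pi_t\chi_t=\Pi_t\cL\chi_t-\kappa_j\Pi_t\chi_t+(n-j)\sum_ae^a\wedge\Pi_t\iota_a\chi_t .
\end{equation}

\begin{lemma}\label{le:module}
Let $\phi\in\cA^i_t$ and $\gamma\in\Lambda^l$, with $i+l\le n-1$. Then
\[
\rho_t(\gamma,\phi):=\Pi_t(\gamma[t]\wedge\phi)-\gamma\wedge\Pi_t\phi
\]
satisfies $|\rho_t(\gamma,\phi)|\le Ce^{-t/4}|\gamma||\phi|$.
\end{lemma}

\begin{proof}
We use induction on $i$ and, for fixed $i$, on $l$. If $l=0$ then $\rho_t=0$, so let $l\ge1$. Put $j=i+l$ and $\phi_s=E_s\phi$ for $0<s\le t$. Then $\cL\phi_s=0$. The operator $\sum_ae^a[s]\wedge\iota_a$ counts the degree at time $s$, so \eqref{eq:kappa} gives
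\[
\cL(\gamma[s]\wedge\phi_s)=-\kappa_l\,\gamma[s]\wedge\phi_s+l\sum_a(\gamma\wedge e^a)[s]\wedge\iota_a\phi_s .
\]
Insert this in \eqref{eq:Pi}. On the right-hand side, write each term of the form $\Pi_s(\gamma'[s]\wedge\phi')$ as $\gamma'\wedge\Pi_s\phi'+\rho_s(\gamma',\phi')$. The terms not involving $\rho_s$ add up to
\[
\big(l(n-j)-\kappa_l-\kappa_j\big)\,\gamma\wedge\Pi_s\phi_s+(l+n-j)\,\gamma\wedge\sum_ae^a\wedge\Pi_s\iota_a\phi_s .
\]
The two coefficients are $-\kappa_i$ and $n-i$. By \eqref{eq:Pi}, this expression is therefore $\gamma\wedge\frac d{ds}\Pi_s\phi_s$. Hence
\begin{align*}
\frac d{ds}\rho_s(\gamma,\phi_s)={}&-(\kappa_l+\kappa_j)\rho_s(\gamma,\phi_s)+l\sum_a\rho_s(\gamma\wedge e^a,\iota_a\phi_s)\\
&+(n-j)\sum_ae^a\wedge\big(\rho_s(\iota_a\gamma,\phi_s)+(-1)^l\rho_s(\gamma,\iota_a\phi_s)\big).
\end{align*}
By the induction hypothesis, the terms after the first are bounded by
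\[
Ce^{-s/4}|\gamma|\Big(|\phi_s|+\sum_a|\iota_a\phi_s|\Big).
\]
By \eqref{eq:rec}, $|\phi_s|\le|\phi|$ and $\sum_a\int_0^t|\iota_a\phi_s|^2ds\le|\phi|^2$. As $s\to0$, $\rho_s(\gamma,\phi_s)$ tends to $0$ if $i\ge1$, and to $-\phi\gamma$ if $i=0$. Since $\kappa_l+\kappa_j\ge\frac12$, variation of constants and the Cauchy-Schwarz inequality finish the proof.
\end{proof}

\subsection{Bundle-valued forms}
Let $F^j$ be the pullback of $\wedge^jT^*M$ from the last factor of $M^k\times M$, and let $d^\nabla$ be the covariant exterior derivative on $F^j$-valued forms. Given $0<t_1<\dots<t_k<t$, we evaluate such a form $c$ at $(\sigma_{t_1},\dots,\sigma_{t_k},\sigma_t)$ in the parallel frame. This gives a random element of $\cA_t\otimes\Lambda^j$, and we put $\|c\|^2=\E|c|^2$. Let $\Pi_t$ act on the factor $\cA_t$, and define $\tr(\gamma\otimes\gamma')=\langle\gamma,\gamma'\rangle$ on $\Lambda^j\otimes\Lambda^j$.

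\begin{lemma}\label{le:trace}
Let $1\le j\le n-1$, and let $c$ be a smooth $F^j$-valued $(j-1)$-form. Then
\[
|\E\tr\Pi_t\,d^\nabla c|\le Ce^{-t/4}\|c\| .
\]
\end{lemma}

\begin{proof}
The operators $\nabla_a$, $e^a\wedge$, $\iota_a$ and $\RR$ refer to the last factor $M$, and the last three act on the form indices. Exterior and interior multiplication on the values are written $\varepsilon'_a$ and $\iota'_a$. The curvature of $F^j$ is $R_{ab}=\nabla^2_{ab}-\nabla^2_{ba}=\varepsilon'_a\iota'_b-\varepsilon'_b\iota'_a$, and so
\begin{equation}\label{eq:contract}
\sum_b\iota'_bR_{ab}=-(n-j)\iota'_a\qquad\text{on }F^j .
\end{equation}

Put $L=\frac12(\sum_a\nabla^2_{aa}-\RR)$ and $\mathsf C=\sum_a\iota_a\iota'_a$. We have
\begin{equation}\label{eq:comm}
Ld^\nabla-d^\nabla L=\sum_{a,b}e^b\wedge R_{ab}\nabla_a,\qquad
\mathsf Cd^\nabla+d^\nabla\mathsf C=\sum_a\iota'_a\nabla_a .
\end{equation}
The second identity holds because $\mathsf C$ is parallel. For the first, commute the covariant derivatives by the Ricci identity. The terms not involving the curvature of $F^j$ cancel, just as for scalar forms, where $-2L$ is the Hodge Laplacian of the last factor. What remains is $\frac12\sum_{a,b}e^b\wedge(\nabla_aR_{ab}+R_{ab}\nabla_a)$, and $R$ is parallel.

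Solve $(\partial_s+L)c_s=0$ backwards from $c_t=c$. On reaching $s=t_k$, restrict to the diagonal of the last two factors, and continue in the same way down to $s=0$. These restrictions commute with $d^\nabla$. We evaluate $c_s$ with its last variable at $\sigma_s$.

For a smooth time-dependent form $\eta_s$, the expression in the parallel frame has It\^o differential
\[
\Big(\partial_s+\tfrac12\sum_a\nabla^2_{aa}\Big)\eta_s\,ds+\sum_a\nabla_a\eta_s\,d\breve B^a_s .
\]
Combined with \eqref{eq:ode}, this gives $\frac d{ds}\|c_s\|^2=h(s)^2$, where
\[
h(s)^2=\sum_a\big(\|\nabla_ac_s\|^2+\|\iota_ac_s\|^2\big).
\]
In particular $\int_0^th(s)^2ds\le\|c\|^2$.

Let $g(s)=\E\tr\Pi_s\,d^\nabla c_s$. This is continuous and piecewise $C^1$, with $g(0+)=0$. Note that $\tr(e^a\wedge w)=\tr(\iota'_aw)$ for $w\in\Lambda^{j-1}\otimes\Lambda^j$. It\^o's formula, \eqref{eq:Pi} and \eqref{eq:comm} give
\begin{align*}
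g'+\kappa_jg&=\E\tr\Pi_s(\partial_s+L)d^\nabla c_s+(n-j)\,\E\tr\Pi_s\mathsf Cd^\nabla c_s\\
&=\sum_{a,b}\E\tr\Pi_s(e^b[s]\wedge R_{ab}\nabla_ac_s)+(n-j)\sum_a\E\tr\Pi_s\iota'_a\nabla_ac_s\\
&\qquad-(n-j)\,\E\tr\Pi_s\,d^\nabla\mathsf Cc_s .
\end{align*}
By Lemma \ref{le:module}, the first sum differs by at most $Ce^{-s/4}h(s)$ from
\[
\sum_{a,b}\E\tr\Pi_s\iota'_bR_{ab}\nabla_ac_s ,
\]
and by \eqref{eq:contract} this cancels the second term. The last term is zero if $j=1$. If $j>1$, it is bounded by $Ce^{-s/4}\|\mathsf Cc_s\|\le Ce^{-s/4}h(s)$, by induction on $j$. Therefore
\[
|g(t)|\le C\int_0^te^{-(t-s)/2}e^{-s/4}h(s)\,ds\le Ce^{-t/4}\|c\| .\qedhere
\]
\end{proof}

\begin{theorem}\label{th:sharp}
For $M=S^n$, $n\ge2$, and all sufficiently large $T$, both $\lambda_{n-1}$ and $\lambda_n$ lie in $[1,\,1+Ce^{-T/2}]$. Hence for each $q\ge1$ the infimum of $\lambda_q$ over all compact $M$ and all $T>0$ is $1$.
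\end{theorem}

\begin{proof}
Let $\omega=\ev_T^*\vol-\ev_{T-1}^*\vol$ and $\phi=\CO(\omega)$. Since $\omega$ is closed, $d\phi=\omega$. As $\kappa_n=0$, we have $E_t\omega=0$ for $t\le T-1$, and $E_t\omega=\vol[t]-\vol[T-1]$ for $t>T-1$. By \eqref{eq:rec},
\[
\hat\omega(t,\cdot)(e_a,\cdot)=\mathbf 1_{t>T-1}\,\widehat{\gamma_a[t]},\qquad\gamma_a=\iota_a\vol\in\Lambda^{n-1}.
\]
This kernel is deterministic, so \eqref{eq:COdef} gives
\begin{equation}\label{eq:norms}
\|\phi\|^2=\|\omega\|^2=\sum_a\int_{T-1}^T|\gamma_a[t]|^2dt\longrightarrow\frac n{\nu_{n-1}}\qquad(T\to\infty).
\end{equation}
The limit comes from Lemma \ref{le:module} with $i=0$.

Let $\chi\in\Cyl^{n-2}$. Applying \eqref{eq:cyl} to $d\chi$, we obtain $F^1$-valued $(n-2)$-forms $c_t$ with $\bb^i_t\,\I^*d\chi=\I^*(c_t(X_i))$. Conditioning on $\I$ shows that
\[
\int_0^T\|c_t\|^2dt=\|\bb\,\widehat{d\chi}\|^2\le\|d\chi\|^2 .
\]
Since $d\chi$ is closed, Lemma \ref{le:flat}(iii) gives $\ba^i_t\,\I^*d\chi=\I^*d(c_t(X_i))$. By \eqref{eq:LW}, the $i$-th component of $P_t\ba_t\,\I^*d\chi$ is then $\I^*((d^\nabla c_t)(X_i))$. Now $\hat\phi=\sI(\bb\hat\omega)$, where $\bb\hat\omega=P\bb\hat\omega$ is $\F^\I_t$-adapted. The It\^o isometry yields
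\begin{align*}
\langle d\chi,\phi\rangle=\E\langle\I^*d\chi,\hat\phi\rangle
&=\sum_a\int_{T-1}^T\E\big\langle(d^\nabla c_t)(e_a),\gamma_a[t]\big\rangle\,dt\\
&=\frac1{\nu_{n-1}}\int_{T-1}^T\E\tr\Pi_t\,d^\nabla(*c_t)\,dt .
\end{align*}
Here $*:F^1\to F^{n-1}$ is the parallel isometry $e^a\mapsto\gamma_a$. By Lemma \ref{le:trace},
\[
|\langle d\chi,\phi\rangle|\le Ce^{-T/4}\|d\chi\| .
\]

So the projection of $\phi$ on $\Image(d^{n-2})$ has norm at most $Ce^{-T/4}$. Subtracting it, we get a co-closed form $\phi_0$ with $d\phi_0=\omega$ and $\|\phi_0\|^2\ge\|\omega\|^2-Ce^{-T/2}$. By \eqref{eq:norms}, for large $T$,
\[
\lambda_{n-1}\le\frac{\|\omega\|^2}{\|\phi_0\|^2}\le1+Ce^{-T/2}.
\]
By Theorem \ref{th:main} we can write $\phi_0=d^*\eta$ with $\eta$ closed. Then
\[
\|\phi_0\|^2=\langle\eta,\omega\rangle\le\lambda_n^{-1/2}\|\phi_0\|\,\|\omega\|,
\]
so $\lambda_n$ satisfies the same bound. The lower bounds are \eqref{eq:gap}.
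\end{proof}

\section{The pullback of the domain and Markov uniqueness}

We return to an arbitrary compact $M$. The domain of $d^q$ was defined by approximation with cylindrical forms. In view of \eqref{eq:flatweak}, the next theorem shows that it can equally be defined by integration by parts. In particular Theorem \ref{th:main} applies to forms which are only known to be closed in this weak sense.

\begin{theorem}\label{th:weak}
Let $q\ge0$ and $\phi\in L^2\Omega^q$. Then $\phi\in\Dom(d^q)$ if and only if $\I^*\phi\in\Dom(d)$. Equivalently, $\cW^q=\cD^q$.
\end{theorem}

\begin{proof}
We show that $\cW^q\subset\cD^q$ by induction on $q$; no hypothesis is used when $q=0$. For $\Phi\in\cW^q$ put $\Gamma\Phi=\bb\,d\Phi$.

\emph{Step 1: one integration.}
If $q\ge1$, then $K\Phi\in\cS^{q-1}\cap\Dom(d)=\cD^{q-1}$, so $dK\Phi\in\cD^q$. By \eqref{eq:yang}, for every $q\geq0$ we get $\Phi-\sI(\Gamma\Phi)\in\cD^q$. In particular $\sI(\Gamma\Phi)\in\cS^q$. This form has $\ba$-component $\Gamma\Phi$ and zero $\bb$-component. Lemma \ref{le:cyl} then shows that $\Gamma\Phi$ is $\cS^q$-valued and that $P\,\Gamma\Phi=\Gamma\Phi$.

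Lemma \ref{le:flat}(iii), applied to the closed form $d\Phi$, shows that $\Gamma\Phi$ takes values in $\Dom(d)$, with $d\,\Gamma\Phi=\ba\,d\Phi$. Thus $\Gamma$ maps $\cW^q$ into the adapted elements of $\cW^q\otimes\mathfrak h$, where $\mathfrak h=L^2([0,T];\R^m)$, and
\begin{equation}\label{eq:step}
\Phi-\sI_P\Gamma\Phi\in\cD^q,\qquad \|\Gamma\Phi\|^2+\|d\,\Gamma\Phi\|^2=\|d\Phi\|^2 .
\end{equation}

\emph{Step 2: iteration.}
Let operators act componentwise on tensor products with Hilbert spaces. Then $\Gamma^N\Phi\in\cW^q\otimes\mathfrak h^{\otimes N}$, and by \eqref{eq:step},
\begin{equation}\label{eq:sum}
\|d\,\Gamma^N\Phi\|^2+\sum_{k=1}^N\|\Gamma^k\Phi\|^2=\|d\Phi\|^2 .
\end{equation}
Define bounded operators on $\cW^q$ by $Q_0=1$ and $Q_N=\sI_PQ_{N-1}\Gamma$. To see that the integrands are adapted, note that $\Gamma\Phi$ vanishes after time $t$ if $\cE_t\Phi=\Phi$. Note also that $\sI_P(u)$ is fixed by $\cE_t$ if $u$ is adapted and vanishes after time $t$. By induction, $Q_N$ is well defined and preserves the forms fixed by $\cE_t$. We have
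\[
1-Q_N=(1-\sI_P\Gamma)+\sI_P(1-Q_{N-1})\Gamma .
\]
So \eqref{eq:step} and Proposition \ref{pr:IP} give $\Phi-Q_N\Phi\in\cD^q$ for all $N$.

\emph{Step 3: the remainder.}
Fix $N$, and put $u_k=Q_{N-k}\Gamma^k\Phi$ for $0\le k\le N$. Then $u_N=\Gamma^N\Phi$, $u_0=Q_N\Phi$ and $u_{k-1}=\sI_P(u_k)$. Here $\sI_P$ and $P$ act on the factor $\mathfrak h$ produced by the last application of $\Gamma$. Write $\delta=\|\Gamma^N\Phi\|$ and $\alpha_k=\|P^\perp u_k\|$. The It\^o isometry gives $\|u_{k-1}\|^2=\|u_k\|^2-\alpha_k^2$, whence
\begin{equation}\label{eq:telescope}
\|u_k\|\le\delta,\qquad\sum_{k=1}^N\alpha_k^2\le\delta^2 .
\end{equation}
By Lemmas \ref{le:flat}(ii) and \ref{le:mult},
\[
\|du_{k-1}\|^2=\|P\,du_k+dP\wedge u_k\|^2+\|Pu_k\|^2 .
\]
Differentiating $P^2=P$ gives $P\,dP=(dP)P^\perp$. Splitting the first term according to $P$ and $P^\perp$, we obtain
\begin{align*}
\|du_{k-1}\|^2&=\|P\,du_k+dP\wedge P^\perp u_k\|^2+\|P^\perp dP\wedge u_k\|^2+\|Pu_k\|^2\\
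&\le(\|du_k\|+C\alpha_k)^2+C^2\delta^2 .
\end{align*}
We used \eqref{eq:mult}, which applies because the components of $u_k$ and $P^\perp u_k$ lie in $\cS^q$. The constant $C$ is independent of $k$ and $N$. By descending induction on $k$,
\[
\|du_k\|\le\|du_N\|+C\sum_{j>k}\alpha_j+C\delta\sqrt{N-k}.
\]
By \eqref{eq:telescope}, $\sum_j\alpha_j\le\delta\sqrt N$. Together with \eqref{eq:sum}, this gives
\[
\|Q_N\Phi\|\le\|\Gamma^N\Phi\|,\qquad
\|d\,Q_N\Phi\|\le\|d\Phi\|+2C\sqrt N\,\|\Gamma^N\Phi\| .
\]

By \eqref{eq:sum} the series $\sum_N\|\Gamma^N\Phi\|^2$ converges, so $N\|\Gamma^N\Phi\|^2\to0$ along a subsequence. Along it, the forms $\Phi-Q_N\Phi$ are bounded in the Hilbert space $\cD^q$ and converge to $\Phi$ in $L^2$. By weak compactness, $\Phi\in\cD^q$.
\end{proof}

Let $\mathbb D^{2,1}=\Dom(d^0)$. Let $\mathbb W^{2,1}$ be the weak Sobolev space of \cite{EL07}: it consists of the $L^2$ functions on $C_{x_0}$ having an $L^2$ derivative in the sense of integration by parts against $\mathbb D^{2,1}$ $H$-vector fields.

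\begin{corollary}
For every compact Riemannian manifold, $\mathbb W^{2,1}=\mathbb D^{2,1}$. The Ornstein-Uhlenbeck operator $-d^*d$ with domain $\Cyl^0$ is Markov unique.
\end{corollary}

\begin{proof}
By Theorem 6.1 of \cite{EL07}, $f\in\mathbb W^{2,1}$ if and only if $f\circ\I\in\Dom(d)$ on Wiener space. The equality is therefore the case $q=0$ of Theorem \ref{th:weak}. Using results of Eberle \cite{Eb}, Elworthy and Li showed that this equality is equivalent to Markov uniqueness; see Section 6 of \cite{EL07} or Section 2.2 of \cite{EL06}.
\end{proof}

\end{document}
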